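\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.25in,centering]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Disc}{\overline{\mathbb{D}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\jsr}{\operatorname{jsr}}

\title{A topologically simple radical Banach algebra}
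\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a separable radical Banach algebra which is topologically simple, answering a question that goes back at least to the 1970s. It is a norm-closed algebra of operators on Hilbert space, and it has a contractive approximate identity. More generally, the ideal lattice of every $\mathrm{C}^*$-algebra is the lattice of closed ideals of a radical operator algebra. We obtain this from a correspondence between the closed ideals of a Toeplitz algebra and the invariant closed ideals of a fibre, modelled on the disassembly of ideals in Steinberg algebras due to Rigby and van den Hove.
\end{abstract}

\maketitle

\section{Introduction}

The structure theory of Banach algebras works well for semisimple algebras and says little about radical ones. Even the most basic questions about their closed ideals are hard. Must a radical Banach algebra of dimension greater than one have a nontrivial closed ideal? Which lattices occur as its lattice of closed ideals? A Banach algebra $A$ is \emph{topologically simple} if $A^2\ne0$ and its only closed two-sided ideals are $0$ and $A$. Such an algebra is either primitive or radical, and the first question asks whether the second alternative ever occurs.

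This question owes much of its prominence to Cusack \cite{cusack}. He showed that a discontinuous derivation on a semiprime Banach algebra, or a discontinuous epimorphism onto one, would give rise to a topologically simple radical Banach algebra. We refer to \cite{dales} for this circle of problems, and to \cite{esterle} for the commutative case. In pure algebra, simple radical rings were constructed by S\k{a}siada \cite{sasiada} and simple nil rings by Smoktunowicz \cite{smoktunowicz}. The closest analytic results concern modules rather than ideals. Read \cite{read} constructed a quasinilpotent operator on $\ell^1$ with no nontrivial closed invariant subspace, so a radical Banach algebra can have a topologically irreducible representation; see also Dixon \cite{dixon}. We know of no earlier example of a topologically simple radical Banach algebra, commutative or not.

Our method comes from the theory of groupoid algebras. Rigby and van den Hove \cite[Theorem 3.2]{rvdh} classify the ideals of a Steinberg algebra by compressing them from both sides and passing to a limit. An ideal is thereby \emph{disassembled} into ideals of much smaller fibre algebras. These fibre ideals are invariant under certain translations, and the original ideal can be reassembled from them. Related descriptions of ideals appear in \cite{steinberg} and, for $\mathrm{C}^*$-algebras, in \cite{cn}. We use this idea in the opposite direction. We first choose a fibre and its translations, and then build an algebra around them for which a disassembly theorem holds. The fibre may have many closed ideals, as radical algebras usually do, provided that the translations leave none of the nontrivial ones invariant.

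The algebra that we build is a non-selfadjoint version of Pimsner's Toeplitz algebra \cite{pimsner}. Such algebras were used by Harnisch and Kirchberg \cite{hk} to prescribe the ideal lattices of $\mathrm{C}^*$-algebras, and for selfadjoint fibres our correspondence is of a familiar kind. The two-sided limit is a form of Cuntz's compression argument \cite{cuntz}, and reassembly is carried out with Popescu's Poisson kernel \cite{popescu}.

The real difficulty lies in the choice of the fibre, which has to meet three competing demands. Firstly, the translations must turn small ideals into large ones. For the triangular compact operators on $L^2(\RR)$, this is achieved by affine changes of variable. Secondly, the resulting algebra must be radical, and changes of variable on their own destroy this property (Example~\ref{ex:not radical}). We therefore attach a scalar factor to each operator, and arrange that this factor becomes small after many changes of variable. Thirdly, the scalar factors must not create invariant ideals of their own. In particular, they may decay but must never die out completely, and this has to remain true for uniform limits. We achieve this with holomorphic functions on an infinite tree of discs.

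The outcome is Theorem~\ref{main}. For every $\mathrm{C}^*$-algebra $D$, it gives a norm-closed algebra $A_D$ of quasinilpotent operators on a Hilbert space, with a contractive approximate identity, whose lattice of closed ideals is isomorphic to that of $D$. Taking $D=\CC$, we find that \emph{there is a separable, topologically simple, radical Banach algebra} (Corollary~\ref{simple}). The example is not commutative, and it does not decide Cusack's automatic continuity problems. It does show that they cannot be settled by ruling out topologically simple radical algebras.

Section~\ref{sec:prelim} introduces the Toeplitz algebras, and Section~\ref{sec:disassembly} proves the disassembly theorem for them. Section~\ref{sec:lattice} deals with operations on ideals and gives a criterion for a Toeplitz algebra to be radical. Section~\ref{sec:discs}, which is independent of the preceding ones, treats the tree of discs. We put the pieces together in Section~\ref{sec:main}. The proofs use only standard functional analysis.

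\section{Preliminaries on operator algebras and Toeplitz algebras}\label{sec:prelim}

All algebras are complex, and all ideals are two-sided. We write $\Lat(A)$ for the lattice of closed ideals of a Banach algebra $A$, and $IJ$ for the \emph{closed} linear span of the products of elements of $I$ and $J$. Recall that $A$ is radical if and only if each of its elements is quasinilpotent. The \emph{joint spectral radius} of a nonempty bounded set $K\subseteq A$ is
\[
\jsr(K)=\lim_{N\to\infty}\sup\big\{\|a_1\cdots a_N\|^{1/N}\mid a_1,\dots,a_N\in K\big\}.
\]
Following \cite{st}, we call $A$ \emph{compactly quasinilpotent} if $\jsr(K)=0$ for every nonempty compact $K\subseteq A$. Taking $K$ to be a single point shows that such an algebra is radical.

An \emph{operator algebra} is a norm-closed subalgebra of $B(H)$ for some Hilbert space $H$. Approximate identities are two-sided, and \emph{cai} stands for contractive approximate identity.

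\begin{lemma}\label{multipliers}
Let $A\subseteq B(H)$ be an operator algebra with a cai, let $I\in\Lat(A)$, and let $m\in B(H)$. If $mA\subseteq A$ then $mI\subseteq I$, and if $Am\subseteq A$ then $Im\subseteq I$.
\end{lemma}

\begin{proof}
If $(e_\lambda)$ is a cai and $a\in I$, then $ma=\lim(me_\lambda)a$ and $am=\lim a(e_\lambda m)$.
\end{proof}

\subsection{Triangular algebras}

A \emph{flag} on $H$ is a finite sequence $Q_1,\dots,Q_b$ of mutually orthogonal projections with sum $1$. An operator $a$ is \emph{triangular} for this flag if $Q_iaQ_j=0$ whenever $i>j$. The \emph{diagonal map} of the flag is the linear contraction $\Phi(a)=\sum_iQ_iaQ_i$. The next lemma is essentially the easy half of Ringrose's description of the radical of a nest algebra \cite{ringrose}.

\begin{lemma}\label{ringrose}
Let $A\subseteq B(H)$ be an operator algebra which is triangular for each of a sequence of flags, with diagonal maps $\Phi_k$. Suppose that $\|\Phi_k(a)\|\to0$ for all $a$ in a set with dense span in $A$. Then $A$ is compactly quasinilpotent.
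\end{lemma}

\begin{proof}
Let $K\subseteq A$ be compact, let $c=\sup_{a\in K}\|a\|$, and let $\varepsilon>0$. The $\Phi_k$ are linear contractions, so they tend to $0$ pointwise on $A$ and uniformly on $K$. Fix $k$ with $\|\Phi_k(a)\|\le\varepsilon$ on $K$, and let $b$ be the length of the corresponding flag. Write each $a\in K$ as $\Phi_k(a)+(a-\Phi_k(a))$. A product of triangular operators vanishes if at least $b$ of its factors have zero diagonal. So for $N\ge b$ and $a_1,\dots,a_N\in K$,
\[
\|a_1\cdots a_N\|\le\sum_{i<b}\binom Ni(2c)^i\varepsilon^{N-i}.
\]
Hence $\jsr(K)\le\varepsilon$.
\end{proof}

The following example will accompany us throughout.

\begin{example}\label{ex:V}
Let $V\subseteq B(L^2(\RR))$ be the norm closure of the algebra of integral operators whose kernel $\kappa(s,t)$ is square-integrable and vanishes for $s>t$. It is a separable algebra of compact operators.

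Write $\xi\eta^*$ for the operator $\zeta\mapsto\langle\zeta,\eta\rangle\xi$. For $p\le q$, let $V_{p,q}\subseteq V$ be the set of all $\xi\eta^*$ with $\xi$ supported in $(-\infty,p]$ and $\eta$ supported in $[q,\infty)$. Up to a null set, the half-plane $s<t$ is a countable disjoint union of rectangles lying strictly above the diagonal. Hence the sets $V_{p,q}$ with $p<q$ together have dense span in $V$.

Let $v_n$ be the operator whose kernel equals $n$ where $-n\le s\le t\le\min(s+\frac1n,n)$, and $0$ elsewhere. It is a compression of an averaging operator, so $\|v_n\|\le1$. Both $v_n$ and $v_n^*$ tend strongly to $1$. Since $V$ consists of compact operators, $(v_n)$ is a cai for $V$.

The points $i2^{-k}$ with $i\in\ZZ$ and $|i|\le k2^k$ cut $\RR$ into finitely many intervals. Multiplication by their indicator functions, taken from left to right, gives the \emph{$k$-th standard flag}, and $V$ is triangular for it. We have $\|\Phi_k(\xi\eta^*)\|=\max_i\|Q_i\xi\|\,\|Q_i\eta\|\to0$. Therefore
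\begin{equation}\label{compact diagonal}
\|\Phi_k(v)\|\to0\qquad\text{for all }v\in V.
\end{equation}
So $V$ is radical. It is far from topologically simple, since the closed span of each $V_{p,q}$ is an ideal with square zero.

An increasing affine bijection $\phi$ of $\RR$ gives a unitary $U_\phi\zeta=(\phi')^{-1/2}\,\zeta\circ\phi^{-1}$, and
\begin{equation}\label{move V}
U_\phi V_{p,q}U_\phi^*=V_{\phi(p),\phi(q)}.
\end{equation}
Thus conjugation by $U_\phi$ is an automorphism of $V$. We call $t\mapsto t+1$, $t\mapsto t-1$ and $t\mapsto t/2$ the \emph{basic affine maps}. Their composites include $t\mapsto(t+i)/2^n$ for all $i\in\ZZ$ and $n\ge0$. So a suitable composite carries any given compact interval into any given interval of positive length.
\end{example}

\subsection{The Toeplitz algebra of a translation system}

\begin{definition}\label{def:system}
Let $M\subseteq B(H_0)$ be a $\mathrm{C}^*$-algebra containing the identity operator. A \emph{translation system} $(R,\theta)$ consists of a closed subalgebra $R\subseteq M$ with a cai $(e_\lambda)$, and a sequence $(\theta_j)_{j\in\NN}$ of unital $*$-endomorphisms of $M$, such that:
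\begin{enumerate}[\rm(T1)]
\item for each $j$, we have $\theta_j(R)\subseteq R$, and $(\theta_j(e_\lambda))$ is an approximate identity for $R$;
\item $\theta_j=\id$ for infinitely many $j$.
\end{enumerate}
We call $R$ the \emph{fibre} and the $\theta_j$ the \emph{translations}.
\end{definition}

By (T1), the sets $\theta_j(R)R$ and $R\theta_j(R)$ have dense span in $R$. It follows that $\theta_j$ carries \emph{every} cai of $R$ to a cai of $R$, and hence so does any composite of translations.

\begin{notation}
Let $W$ be the set of finite words in the alphabet $\NN=\{1,2,\dots\}$, including the empty word $\varnothing$. Put $H=\ell^2(W)\otimes H_0$. For $\mu=j_1\cdots j_n\in W$, we write $|\mu|=n$ and $\theta_\mu=\theta_{j_n}\circ\dots\circ\theta_{j_1}$, with $\theta_\varnothing=\id$. Define isometries $S_\mu$ on $H$ and a $*$-homomorphism $\rho:M\to B(H)$ by
\[
S_\mu(\delta_w\otimes\zeta)=\delta_{\mu w}\otimes\zeta,\qquad
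\rho(m)(\delta_w\otimes\zeta)=\delta_w\otimes\theta_w(m)\zeta.
\]
\end{notation}

These operators satisfy $S_\mu S_\nu=S_{\mu\nu}$, $S_i^*S_j=\delta_{ij}1$, and
\begin{equation}\label{covariance}
\rho(m)S_\mu=S_\mu\rho(\theta_\mu(m)),\qquad S_\mu^*\rho(m)=\rho(\theta_\mu(m))S_\mu^*.
\end{equation}

\begin{definition}
The \emph{Toeplitz algebra} $\T=\T(R,\theta)$ is the closed linear span of the \emph{monomials} $S_\mu\rho(r)S_\nu^*$, where $\mu,\nu\in W$ and $r\in R$.
\end{definition}

By \eqref{covariance}, monomials multiply according to the rule
\begin{equation}\label{product}
S_\mu\rho(r)S_\nu^*\cdot S_\alpha\rho(r')S_\beta^*=
\begin{cases}
S_{\mu\gamma}\,\rho(\theta_\gamma(r)r')\,S_\beta^*&\text{if }\alpha=\nu\gamma,\\
S_\mu\,\rho(r\theta_\gamma(r'))\,S_{\beta\gamma}^*&\text{if }\nu=\alpha\gamma,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
So $\T$ is an operator algebra, and it is separable if $R$ is. Since each $(\theta_\gamma(e_\lambda))$ is a cai for $R$, the net $(\rho(e_\lambda))$ is a cai for $\T$. Multiplying a monomial on either side by $S_j$ or $S_j^*$ gives a monomial or $0$. By Lemma~\ref{multipliers}, every closed ideal of $\T$ is therefore stable under these multiplications.

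We regard $a\in\T$ as a matrix $(a(\mu,\nu))_{\mu,\nu\in W}$ of operators on $H_0$. The monomial $a=S_\alpha\rho(r)S_\beta^*$ has entries
\begin{equation}\label{entries}
a(\alpha w,\beta w)=\theta_w(r)\qquad(w\in W),
\end{equation}
and all its other entries are zero. Hence every entry of every element of $\T$ lies in $R$. We define a linear contraction
\[
E:\T\to R,\qquad E(a)=a(\varnothing,\varnothing).
\]
It satisfies $E(\rho(r))=r$ and $E(S_\mu^*aS_\nu)=a(\mu,\nu)$.

\section{Disassembly of closed ideals}\label{sec:disassembly}

Fix a translation system $(R,\theta)$ with Toeplitz algebra $\T$. We first show that $E$ can be computed inside $\T$ as a two-sided limit.

\begin{lemma}\label{limit}
Let $j\to\infty$ through the indices with $\theta_j=\id$. Then $S_j^*aS_j\to\rho(E(a))$ in norm, for every $a\in\T$.
\end{lemma}

\begin{proof}
All the maps involved are linear contractions, so we may assume that $a=S_\alpha\rho(r)S_\beta^*$. If $\alpha=\beta=\varnothing$, then $S_j^*aS_j=\rho(\theta_j(r))=\rho(r)$. Otherwise $E(a)=0$, and $S_j^*aS_j=0$ as soon as $j$ occurs in neither $\alpha$ nor $\beta$.
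\end{proof}

\subsection{Disassembly and reassembly}

Adopting the terminology of \cite{rvdh}, we define the \emph{disassembly} of $I\in\Lat(\T)$ and the \emph{reassembly} of a closed subspace $Y\subseteq R$ by
\[
Y_I=E(I),\qquad \I(Y)=\{a\in\T\mid a(\mu,\nu)\in Y\text{ for all }\mu,\nu\in W\}.
\]

\begin{theorem}\label{disassembly}
The map $I\mapsto Y_I$ is a bijection from $\Lat(\T)$ to the set $\Lat_\theta(R)$ of closed subspaces $Y\subseteq R$ such that:
\begin{enumerate}[\rm(D1)]
\item $Y$ is an ideal of $R$;
\item $\theta_j(Y)\subseteq Y$ for all $j\in\NN$.
\end{enumerate}
Its inverse is $Y\mapsto\I(Y)$. Moreover, for $Y\in\Lat_\theta(R)$, the ideal $\I(Y)$ equals the closed span $\langle Y\rangle$ of the monomials $S_\mu\rho(y)S_\nu^*$ with $y\in Y$.
\end{theorem}

The proof occupies Lemmas~\ref{dis1}--\ref{dis3}.

\begin{lemma}\label{dis1}
If $I\in\Lat(\T)$, then $Y_I=\{r\in R\mid\rho(r)\in I\}$. This set belongs to $\Lat_\theta(R)$, and $\langle Y_I\rangle\subseteq I\subseteq\I(Y_I)$.
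\end{lemma}

\begin{proof}
If $a\in I$, then $S_j^*aS_j\in I$ for all $j$, and so $\rho(E(a))\in I$ by Lemma~\ref{limit}. Together with $E\circ\rho=\id$ on $R$, this gives the first assertion. In particular $Y_I$ is a closed ideal of $R$. It satisfies (D2) because $\rho(\theta_j(r))=S_j^*\rho(r)S_j$. Finally, $S_\mu\rho(y)S_\nu^*\in I$ for $y\in Y_I$, and $a(\mu,\nu)=E(S_\mu^*aS_\nu)\in Y_I$ for $a\in I$.
\end{proof}

\begin{lemma}\label{dis2}
If $Y\in\Lat_\theta(R)$, then $\langle Y\rangle$ is a closed ideal of $\T$, with $\langle Y\rangle\subseteq\I(Y)$ and $E(\langle Y\rangle)=Y$.
\end{lemma}

\begin{proof}
It is an ideal by \eqref{product}, and it lies in $\I(Y)$ by \eqref{entries}. Hence $E(\langle Y\rangle)\subseteq Y$. Equality holds because $\rho(Y)\subseteq\langle Y\rangle$.
\end{proof}

\begin{lemma}\label{dis3}
If $Y\in\Lat_\theta(R)$, then $\I(Y)\subseteq\langle Y\rangle$.
\end{lemma}

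\begin{proof}
Let $n\ge2$ and $t=1-\frac1n$, and let $W_n$ be the set of words in the letters $1,\dots,n$. Consider the projections
\[
P_l=\sum_{\mu\in W_n,\ |\mu|=l}S_\mu S_\mu^*\qquad(l\ge0).
\]
They commute with $\rho(M)$, and so does $\Delta=(1-t^2P_1)^{1/2}$. For $\mu\in W_n$, put $k_\mu=t^{|\mu|}\Delta S_\mu^*$. The sum of $k_\mu^*k_\mu$ over the words of length $l$ is $t^{2l}P_l-t^{2l+2}P_{l+1}$. Therefore
\begin{equation}\label{telescope}
\sum_{\mu\in W_n,\ |\mu|<N}k_\mu^*k_\mu=1-t^{2N}P_N\qquad(N\ge1).
\end{equation}
Let $F$ be the finite set of words in $W_n$ of length less than $n^2$, and define
\[
\Psi_n(a)=\sum_{\mu,\nu\in F}k_\mu^*\,\rho(a(\mu,\nu))\,k_\nu\qquad(a\in\T).
\]
The matrix $(a(\mu,\nu))_{\mu,\nu\in F}$ is a compression of $a$. Applying the $*$-homomorphism $\rho$ to its entries does not increase its norm. The column $(k_\nu)_{\nu\in F}$ is a contraction by \eqref{telescope}. So $\Psi_n$ is a linear contraction.

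Let $a=S_\alpha\rho(r)S_\beta^*$. Take $n$ so large that $\alpha,\beta\in F$, and put $N=n^2-\max(|\alpha|,|\beta|)$. Then \eqref{entries}, \eqref{covariance} and \eqref{telescope} give
\begin{align*}
\Psi_n(a)&=t^{|\alpha|+|\beta|}\,S_\alpha\Big(\sum_{w\in W_n,\ |w|<N}t^{2|w|}S_w\Delta\rho(\theta_w(r))\Delta S_w^*\Big)S_\beta^*\\
&=t^{|\alpha|+|\beta|}\,S_\alpha\rho(r)(1-t^{2N}P_N)S_\beta^*.
\end{align*}
As $n\to\infty$, we have $t\to1$ and $t^{2N}\to0$. Hence $\Psi_n(a)\to a$ for monomials, and therefore for all $a\in\T$.

Finally, for $y\in Y$ we have
\[
k_\mu^*\rho(y)k_\nu=t^{|\mu|+|\nu|}\Big(S_\mu\rho(y)S_\nu^*-t^2\sum_{j=1}^nS_{\mu j}\rho(\theta_j(y))S_{\nu j}^*\Big)\in\langle Y\rangle.
\]
So if $a\in\I(Y)$, then $\Psi_n(a)\in\langle Y\rangle$ for all $n$, and thus $a\in\langle Y\rangle$.
\end{proof}

Lemmas~\ref{dis2} and~\ref{dis3} show that $\I(Y)=\langle Y\rangle$ is a closed ideal with disassembly $Y$. Lemma~\ref{dis1} then gives $I=\I(Y_I)$ for every closed ideal $I$. This proves Theorem~\ref{disassembly}.

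\section{Operations on ideals, and the radical}\label{sec:lattice}

Disassembly and reassembly both preserve inclusions, so they are lattice isomorphisms. As in the algebraic setting \cite[Proposition 4.1]{rvdh}, products are preserved too.

\begin{proposition}\label{operations}
For $I,J\in\Lat(\T)$, we have
\[
Y_{I\cap J}=Y_I\cap Y_J,\qquad Y_{\overline{I+J}}=\overline{Y_I+Y_J},\qquad Y_{IJ}=Y_IY_J.
\]
\end{proposition}

\begin{proof}
The set $\Lat_\theta(R)$ is closed under intersections and closed sums, which gives the first two identities. Since $\rho(Y_I)\rho(Y_J)\subseteq IJ$, we have $Y_IY_J\subseteq Y_{IJ}$. Conversely, $I=\langle Y_I\rangle$ and $J=\langle Y_J\rangle$, so \eqref{product} and (D2) give $IJ\subseteq\langle Y_IY_J\rangle$. Now apply $E$.
\end{proof}

\subsection{Radical Toeplitz algebras}

For $\T$ to be radical, we ask that the fibre be radical in a way that is uniform over all translations.

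\begin{proposition}\label{radical criterion}
Suppose that $R$ is triangular for each of a sequence of flags on $H_0$, with diagonal maps $\Phi_k$. Suppose also that
\begin{equation}\label{uniform}
\lim_{k\to\infty}\ \sup_{w\in W}\|\Phi_k(\theta_w(r))\|=0
\end{equation}
for all $r$ in a set with dense span in $R$. Then $\T$ is compactly quasinilpotent.
\end{proposition}

\begin{proof}
Replace each projection $Q$ in each flag by $1\otimes Q$. This gives flags on $H$ which commute with all the $S_\mu$, and $\T$ is triangular for them. The $k$-th diagonal map sends $S_\mu\rho(r)S_\nu^*$ to
\[
S_\mu\Big(\bigoplus_{w\in W}\Phi_k(\theta_w(r))\Big)S_\nu^*,
\]
whose norm is at most the supremum in \eqref{uniform}. So Lemma~\ref{ringrose} applies.
\end{proof}

The uniformity cannot be omitted, as our running example shows.

\begin{example}\label{ex:not radical}
Take $R=V$ and $M=B(L^2(\RR))$. Let the translations be the identity, repeated infinitely often, and the conjugations by $U_\phi$ for the three basic affine maps $\phi$.

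Let $0\ne y\in Y\in\Lat_\theta(V)$. Choose $\xi_0,\eta_0$ supported in some interval $[-m,m]$ with $\langle y\xi_0,\eta_0\rangle=1$. For $\xi\eta^*\in V_{-m,m}$, we have $\xi\eta^*=(\xi\eta_0^*)y(\xi_0\eta^*)\in Y$. By \eqref{move V}, $Y$ contains $V_{p,q}$ whenever $p<q$, so $Y=V$. Hence $\T$ is topologically simple.

However, $\T$ is not radical. Let $U=U_\phi$ for $\phi(t)=t/2$, and let $\theta_j$ be the corresponding translation. Take unit vectors $\xi$ and $\eta$ supported in $[-2,-1]$ and $[1,2]$ respectively. Then
\[
x=\rho(\xi\eta^*),\qquad a=\rho(\xi(U\xi)^*)S_j^*,\qquad b=S_j\rho((U\eta)\eta^*)
\]
belong to $\T$ and satisfy $x=axb$. Thus $\|a^N\|\,\|b^N\|\ge1$ for all $N$.
\end{example}

\section{Hol\-o\-mor\-phic functions on a tree of discs}\label{sec:discs}

We now construct the scalar factor that will repair Example~\ref{ex:not radical}.

\subsection{The space and its self-maps}

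Let $\Disc$ be the closed unit disc, let $C=\{\zeta\in\CC\mid|\zeta|\le\frac12\}$, and let $C_\QQ=C\cap\QQ(i)$. Define
\[
\Omega=\big\{\omega=(\omega_1,\omega_2,\dots)\in\Disc^{\,\NN}\mid\text{for all }n,\text{ if }\omega_n\notin C\text{ then }\omega_{n+1}=1\big\}.
\]
This set is closed in the product topology, so it is compact and metrisable. Since $1\notin C$, once a coordinate leaves $C$, all the later ones equal $1$.

Write $\one=(1,1,\dots)$, and denote concatenation of sequences by juxtaposition. For each $n\ge0$ and $c\in C^n$, the space $\Omega$ contains a disc $\{c\,\zeta\,\one\mid\zeta\in\Disc\}$. At each point with $\zeta\in C$, the next disc is attached by its boundary point $1$. For $d\ge0$, put
\[
\Omega_d=\{\omega\in\Omega\mid\omega_1,\dots,\omega_d\in C\},\qquad
\Lambda_d=\{\omega\in\Omega\mid\omega_{d+1}=1\},
\]
and put $\Omega_\infty=\bigcap_d\Omega_d=C^\NN$. The compact sets $\Omega_d$ decrease, the compact sets $\Lambda_d$ increase, and
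\begin{equation}\label{cover}
\Omega=\Omega_d\cup\Lambda_d\quad\text{for all }d,\qquad\Omega\setminus\Omega_\infty=\bigcup_d\Lambda_d.
\end{equation}

\begin{definition}
Let $\mathcal O$ be the algebra of all $f\in C(\Omega)$ such that $\zeta\mapsto f(c\,\zeta\,\one)$ is holomorphic on the open unit disc, for all $n\ge0$ and $c\in C^n$. Let $X$ be the ideal of all $f\in\mathcal O$ which vanish on $\Omega_\infty$.
\end{definition}

Both are closed in $C(\Omega)$, and hence separable. The algebra $\mathcal O$ contains the constants and the coordinate functions. Write $\|f\|_d=\sup_{\Omega_d}|f|$. By compactness,
\begin{equation}\label{decay}
\|f\|_d\to0\quad\text{as }d\to\infty,\qquad\text{for all }f\in X.
\end{equation}

For $K\ge1$ and $c\in C^K$, define continuous self-maps of $\Omega$ by
\[
\tau_c(\omega)=(c_1,\dots,c_K,\omega_{K+1},\omega_{K+2},\dots),\qquad
\pi(\omega)=(0,\omega_1,\omega_2,\dots).
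\]
It is immediate that, for all $d$,
\begin{equation}\label{depth}
\tau_c(\Omega_d)\subseteq\Omega_d,\qquad\pi(\Omega_d)\subseteq\Omega_{d+1},\qquad\tau_c(\Lambda_K)=\{c\,\one\}.
\end{equation}

\begin{lemma}\label{X basic}
Let $\sigma$ be the identity map, the map $\pi$, or one of the maps $\tau_c$.
\begin{enumerate}[\rm(1)]
\item If $f\in X$, then $f\circ\sigma\in X$.
\item There is a sequence $(h_n)$ in $X$, independent of $\sigma$, such that $(h_n\circ\sigma)$ is a cai for $X$. Its first term $h=h_1$ satisfies $h(\one)=1$ and $h\circ\pi=\frac23h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On each disc $\{c'\zeta\,\one\mid\zeta\in\Disc\}$, the map $\sigma$ is either constant or of the form $c'\zeta\,\one\mapsto c''\zeta\,\one$, where $c''$ is a finite sequence in $C$. Also $\sigma(\Omega_\infty)\subseteq\Omega_\infty$.

(2) Using the principal branch of the $n$-th root, define
\[
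h_n(\omega)=\prod_{i=1}^\infty\Big(\frac{2+\omega_i}3\Big)^{1/n}.
\]
Every factor belongs to $\mathcal O$ and has modulus at most $1$. The partial products of length at least $d$ all agree on $\Lambda_d$, and they are bounded by $(5/6)^{d/n}$ on $\Omega_d$. By \eqref{cover}, they converge uniformly to a function $h_n\in X$ of norm at most $1$. The formulas for $h$ are clear.

On $\Lambda_d$ only the first $d$ factors differ from $1$, so $h_n\to1$ uniformly on $\Lambda_d$. The set $\sigma(\Lambda_d)$ lies in some $\Lambda_{d'}$, so the same is true of $h_n\circ\sigma$. For $f\in X$, it follows from \eqref{cover} that $\limsup_n\|(h_n\circ\sigma)f-f\|\le2\|f\|_d$ for every $d$. Now use \eqref{decay}.
\end{proof}

\subsection{Invariant submodules}

Although the functions in $X$ decay along the sets $\Omega_d$, they are determined by their values far out in the tree.

\begin{lemma}\label{uniqueness}
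Let $f\in\mathcal O$ and $K\ge0$. If $f(c\,\one)=0$ for all $c\in C_\QQ^K$, then $f$ vanishes on $\Lambda_K$.
\end{lemma}

\begin{proof}
We use induction on $K$. The case $K=0$ holds because $\Lambda_0=\{\one\}$. Let $K\ge1$. By continuity, $f(c\,\one)=0$ for all $c\in C^K$. For $c'\in C^{K-1}$, the function $\zeta\mapsto f(c'\zeta\,\one)$ thus vanishes on $C$, and by the identity theorem it vanishes on $\Disc$. So $f$ vanishes on $\Lambda_K\cap\Omega_{K-1}$. Taking $\zeta=1$, we also get $f(c'\one)=0$ for all $c'\in C^{K-1}$, so $f$ vanishes on $\Lambda_{K-1}$ by induction. These two sets cover $\Lambda_K$, by \eqref{cover}.
\end{proof}

For a Banach space $D$, let $X(D)\subseteq C(\Omega,D)$ be the closed span of the functions $f\otimes d:\omega\mapsto f(\omega)d$, with $f\in X$ and $d\in D$. The next theorem is the heart of the construction. When $D=\CC$, it says that $X$ has no nontrivial closed ideal which is invariant under the maps $\tau_c$.

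\begin{theorem}\label{irreducible}
Let $Z\subseteq X(D)$ be a closed subspace. Suppose that $gF\in Z$ and $F\circ\tau_c\in Z$ whenever $F\in Z$, $g\in X$, $K\ge1$ and $c\in C_\QQ^K$. Then
\[
x\otimes F(\omega^0)\in Z\qquad\text{for all }x\in X,\ F\in Z\text{ and }\omega^0\in\Omega.
\]
\end{theorem}

\begin{proof}
Put $d=F(\omega^0)$. If $\omega^0\in\Omega_\infty$ then $d=0$, so assume that $\omega^0\notin\Omega_\infty$. Let $0<\varepsilon<1$. By \eqref{cover} and \eqref{decay}, there is a $K\ge1$ with $\omega^0\in\Lambda_K$ and $\|x\|_K<\varepsilon$.

If $\psi\in D^*$, then $\psi\circ F\in X$. By Lemma~\ref{uniqueness}, any $\psi$ which annihilates all the vectors $F(c\,\one)$ with $c\in C_\QQ^K$ also annihilates $d$. So the Hahn--Banach theorem gives a finite linear combination
\[
d'=\sum_{c\in C_\QQ^K}\lambda_cF(c\,\one)\qquad\text{with }\|d'-d\|<\varepsilon.
\]
The function $G=\sum_c\lambda_c\,F\circ\tau_c$ belongs to $Z$. By \eqref{depth}, it is constantly equal to $d'$ on $\Lambda_K$.

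Away from $\Lambda_K$ the function $G$ may be very large, and we damp it with a peak function. Let $u(\omega)=\frac12(1+\omega_{K+1})$. Then $u\in\mathcal O$, with $u=1$ on $\Lambda_K$ and $|u|<1$ elsewhere. The compact set on which $\|G(\omega)\|\ge\|d'\|+1$ is disjoint from $\Lambda_K$. Hence $\|u^NG\|\le\|d'\|+1$ for some $N$.

Since $xu^N\in X$, we have $xu^NG\in Z$. This function agrees with $x\otimes d'$ on $\Lambda_K$. On $\Omega_K$, the two differ by at most $\varepsilon(2\|d'\|+1)$. These sets cover $\Omega$, and so
\[
\operatorname{dist}(x\otimes d,Z)\le\varepsilon(2\|d\|+3)+\varepsilon\|x\|.
\]
As $\varepsilon$ was arbitrary and $Z$ is closed, $x\otimes d\in Z$.
\end{proof}

\section{Closed ideals of radical operator algebras}\label{sec:main}

Fix a $\mathrm{C}^*$-algebra $D\subseteq B(H_D)$, with $H_D$ separable if $D$ is separable. For the topologically simple example alone, the reader may take $D=H_D=\CC$.

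\subsection{The fibre and its translations}

Let $M$ be the $\mathrm{C}^*$-algebra of norm-continuous functions from $\Omega$ to $B(L^2(\RR)\otimes H_D)$. We let it act faithfully, by pointwise multiplication, on
\[
H_0=\ell^2(\Omega')\otimes L^2(\RR)\otimes H_D,
\]
where $\Omega'$ is a countable dense subset of $\Omega$. Write $f\otimes v\otimes d$ for the function $\omega\mapsto f(\omega)\,v\otimes d$. For $J\in\Lat(D)$, put
\[
R_J=\overline{\operatorname{span}}\,\{f\otimes v\otimes d\mid f\in X,\ v\in V,\ d\in J\}\subseteq M.
\]
Our fibre is $R_D$. Choose a sequence $(\sigma_j,\phi_j)_{j\in\NN}$ which lists exactly the following countably many pairs:
\begin{enumerate}[\rm(a)]
\item $(\id,\id)$, repeated infinitely often;
\item $(\tau_c,\id)$, for all $K\ge1$ and $c\in C_\QQ^K$;
\item $(\pi,\phi)$, for the three basic affine maps $\phi$.
\end{enumerate}
Define unital $*$-endomorphisms of $M$ by
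\[
\theta_j(m)(\omega)=(U_{\phi_j}\otimes1)\,m(\sigma_j(\omega))\,(U_{\phi_j}\otimes1)^*,
\]
so that
\begin{equation}\label{translation}
\theta_j(f\otimes v\otimes d)=(f\circ\sigma_j)\otimes U_{\phi_j}vU_{\phi_j}^*\otimes d.
\end{equation}
The point of this choice is that every change of variable in $V$ comes with an application of $\pi$, which pushes the scalar factor further out in the tree.

Let $(u_\lambda)$ be a cai for $D$. By Example~\ref{ex:V} and Lemma~\ref{X basic}, the net $(h_n\otimes v_n\otimes u_\lambda)$ is a cai for $R_D$, and so is its image under each $\theta_j$. Thus $(R_D,\theta)$ is a translation system, and we define
\[
A_D=\T(R_D,\theta).
\]

\subsection{The ideal correspondence}

We can now state the main result.

\begin{theorem}\label{main}
Let $D$ be a $\mathrm{C}^*$-algebra. Then $A_D$ is a compactly quasinilpotent, and in particular radical, operator algebra with a contractive approximate identity. The map
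\[
\Lat(D)\to\Lat(A_D),\qquad J\mapsto\I(R_J),
\]
is a lattice isomorphism. If $D$ is separable, then $A_D$ is separable and acts on a separable Hilbert space.
\end{theorem}

The assertions about the approximate identity and separability follow from Section~\ref{sec:prelim}. In view of Theorem~\ref{disassembly}, the rest is contained in Lemmas~\ref{is radical} and~\ref{fibre ideals}.

\begin{lemma}\label{is radical}
The algebra $A_D$ is compactly quasinilpotent.
\end{lemma}

\begin{proof}
Let the standard flags act on the factor $L^2(\RR)$ of $H_0$. Then $R_D$ is triangular for them, and we verify \eqref{uniform} for $r=f\otimes v\otimes d$. We may assume that $f$, $v$ and $d$ have norm at most $1$.

For $w\in W$, let $\ell(w)$ be the number of letters of $w$, counted with repetition, which index a pair of type (c). By \eqref{translation},
\[
\theta_w(r)=(f\circ\sigma)\otimes U_\phi vU_\phi^*\otimes d.
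\]
Here $\phi$ is a composite of $\ell(w)$ basic affine maps. The map $\sigma$ is a composite, in some order, of $\ell(w)$ copies of $\pi$ and some maps $\tau_c$. By \eqref{depth}, $\sigma(\Omega)\subseteq\Omega_{\ell(w)}$. Therefore
\[
\|\Phi_k(\theta_w(r))\|\le\|f\|_{\ell(w)}\,\|\Phi_k(U_\phi vU_\phi^*)\|.
\]
Given $\varepsilon>0$, use \eqref{decay} to choose $L$ with $\|f\|_L<\varepsilon$. If $\ell(w)\ge L$, the right-hand side is less than $\varepsilon$ for every $k$. The words with $\ell(w)<L$ give rise to only finitely many maps $\phi$. So by \eqref{compact diagonal}, the right-hand side is less than $\varepsilon$ for all these words once $k$ is large. Now apply Proposition~\ref{radical criterion}.
\end{proof}

\begin{lemma}\label{fibre ideals}
The map $J\mapsto R_J$ is an order isomorphism from $\Lat(D)$ to $\Lat_\theta(R_D)$.
\end{lemma}

\begin{proof}
Each $R_J$ is a closed ideal of $R_D$, and it satisfies (D2) by \eqref{translation}. For $\xi,\eta\in L^2(\RR)$, there is a bounded linear \emph{slice map}
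\[
R_D\to X(D),\quad y\mapsto y_{\xi,\eta},\qquad\text{with }(f\otimes v\otimes d)_{\xi,\eta}=\langle v\xi,\eta\rangle\,f\otimes d.
\]
The values taken by the slices of the elements of $R_J$ are precisely the elements of $J$. Hence $R_J\subseteq R_{J'}$ if and only if $J\subseteq J'$. It remains to prove surjectivity.

Let $Y\in\Lat_\theta(R_D)$. By Lemma~\ref{multipliers}, $Y$ is stable under multiplication on either side by $g\otimes1\otimes1$, $1\otimes v\otimes1$ and $1\otimes1\otimes d$, for $g\in X$, $v\in V$ and $d\in D$. In particular,
\[
J=\{d\in D\mid x\otimes v\otimes d\in Y\text{ for all }x\in X\text{ and }v\in V\}
\]
is a closed ideal of $D$. Clearly $R_J\subseteq Y$, and we shall prove the reverse inclusion.

For $v\in V$ and $F\in X(D)$, let $v\otimes F\in R_D$ be the function $\omega\mapsto v\otimes F(\omega)$. For $p\le q$, put
\[
Z_{p,q}=\{F\in X(D)\mid v\otimes F\in Y\text{ for all }v\in V_{p,q}\}.
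\]
This is a closed subspace, and it is stable under multiplication by $X$. The translations of type (b) show that it is stable under composition with the maps $\tau_c$ for rational $c$. So Theorem~\ref{irreducible} applies to it. The translations of type (c), together with \eqref{move V}, show that
\begin{equation}\label{move Z}
F\in Z_{p,q}\ \Longrightarrow\ F\circ\pi\in Z_{\phi(p),\phi(q)}
\end{equation}
for each basic affine map $\phi$. Also, $Z_{p,q}\subseteq Z_{p',q'}$ whenever $[p,q]\subseteq[p',q']$.

Let $y\in Y$, and let $\xi_0,\eta_0$ be supported in $[-m,m]$. We claim that every value $d$ of the slice $y_{\xi_0,\eta_0}$ lies in $J$. If $\xi\eta^*\in V_{-m,m}$, then $\xi\eta_0^*$ and $\xi_0\eta^*$ belong to $V$, and so
\[
\xi\eta^*\otimes y_{\xi_0,\eta_0}=(1\otimes\xi\eta_0^*\otimes1)\,y\,(1\otimes\xi_0\eta^*\otimes1)\in Y.
\]
Thus $y_{\xi_0,\eta_0}\in Z_{-m,m}$, and Theorem~\ref{irreducible} gives $h\otimes d\in Z_{-m,m}$. Since $h\circ\pi=\frac23h$, repeated use of \eqref{move Z} gives $h\otimes d\in Z_{\phi(-m),\phi(m)}$ for every composite $\phi$ of basic affine maps. Hence $h\otimes d\in Z_{p,q}$ whenever $p<q$. As $h(\one)=1$, a second application of Theorem~\ref{irreducible} gives $x\otimes d\in Z_{p,q}$ for all $x\in X$. The sets $V_{p,q}$ with $p<q$ have dense span in $V$, so $d\in J$ as claimed.

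Let $\mathcal K$ denote the compact operators on $L^2(\RR)$. Choose finite-rank projections $q_n$ which tend strongly to $1$ and whose ranges consist of compactly supported functions. Each $y(\omega)$ lies in $\mathcal K\otimes D$, so it is the norm limit of $(q_n\otimes1)y(\omega)(q_n\otimes1)$. By the claim, these compressions lie in $\mathcal K\otimes J$. Therefore $y(\Omega)$ is a compact subset of $\mathcal K\otimes J$. If $(u'_\lambda)$ is a cai for $J$, it follows that $y(1\otimes1\otimes u'_\lambda)\to y$ in norm. But $R_D(1\otimes1\otimes u'_\lambda)\subseteq R_J$, and so $y\in R_J$.
\end{proof}

This completes the proof of Theorem~\ref{main}. Since $R_JR_{J'}=R_{J\cap J'}$, Proposition~\ref{operations} also shows that $II'=I\cap I'$ for all closed ideals $I,I'$ of $A_D$.

\subsection{The topologically simple case}

\begin{corollary}\label{simple}
There is a separable, topologically simple, radical Banach algebra $A$. It can be chosen to be a compactly quasinilpotent, norm-closed subalgebra of $B(\ell^2)$ with a contractive approximate identity.
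\end{corollary}

\begin{proof}
Take $A=A_\CC$. By Theorem~\ref{main} it has exactly two closed ideals, so it is nonzero. Since it has an approximate identity, $A^2\ne0$.
\end{proof}

\begin{corollary}
There is an infinite-dimensional, separable, unital operator algebra with exactly three closed ideals, in which the spectrum of every element is a single point.
\end{corollary}

\begin{proof}
Take $\CC1+A$. The spectrum of $\lambda1+a$ is $\{\lambda\}$, so every element outside $A$ is invertible. Hence every proper ideal lies in $A$. Finally, $A$ is infinite-dimensional, because a finite-dimensional radical algebra is nilpotent.
\end{proof}

We finish by pointing out what the example does not do. It is not simple in the algebraic sense. Indeed, suppose that $a=\sum_{i=1}^nb_iac_i$ with $a,b_i,c_i\in A$. Substituting this equation into itself $N$ times, and using that finite subsets of $A$ have joint spectral radius zero, we obtain $a=0$. So no nonzero element $a$ lies in the linear span of $AaA$, although this span is always dense.

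Nor is $A$ commutative. For $0\ne v\in V_{0,1}$, the nonzero element $\rho(h\otimes v\otimes1)$ has square zero, which is impossible in a commutative topologically simple algebra. Our method depends on multiplying from both sides, and it says nothing about whether $\CC$ is the only commutative topologically simple Banach algebra. We also do not know whether any algebra of the kind constructed here admits a discontinuous derivation.

\begin{thebibliography}{99}

\bibitem{cn} J. Christensen and S. Neshveyev, \emph{Isotropy fibers of ideals in groupoid $\mathrm{C}^*$-algebras}, arXiv:2308.10768.

\bibitem{cuntz} J. Cuntz, \emph{Simple $\mathrm{C}^*$-algebras generated by isometries}, Comm. Math. Phys. \textbf{57} (1977), 173--185.

\bibitem{cusack} J. Cusack, \emph{Automatic continuity and topologically simple radical Banach algebras}, J. London Math. Soc. (2) \textbf{16} (1977), 493--500.

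\bibitem{dales} H. G. Dales, \emph{Banach Algebras and Automatic Continuity}, London Math. Soc. Monographs (N.S.) 24, Oxford University Press, 2000.

\bibitem{dixon} P. G. Dixon, \emph{Topologically irreducible representations and radicals in Banach algebras}, Proc. London Math. Soc. (3) \textbf{74} (1997), 174--200.

\bibitem{esterle} J. Esterle, \emph{Quasimultipliers, representations of $H^\infty$, and the closed ideal problem for commutative Banach algebras}, in: Radical Banach Algebras and Automatic Continuity, Lecture Notes in Math. 975, Springer, 1983, 66--162.

\bibitem{hk} H. Harnisch and E. Kirchberg, \emph{The inverse problem for primitive ideal spaces}, preprint (2005), arXiv:2401.05917.

\bibitem{pimsner} M. V. Pimsner, \emph{A class of $\mathrm{C}^*$-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\ZZ$}, in: Free Probability Theory, Fields Inst. Commun. 12, Amer. Math. Soc., 1997, 189--212.

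\bibitem{popescu} G. Popescu, \emph{Poisson transforms on some $\mathrm{C}^*$-algebras generated by isometries}, J. Funct. Anal. \textbf{161} (1999), 27--61.

\bibitem{read} C. J. Read, \emph{Quasinilpotent operators and the invariant subspace problem}, J. London Math. Soc. (2) \textbf{56} (1997), 595--606.

\bibitem{rvdh} S. W. Rigby and T. van den Hove, \emph{A classification of ideals in Steinberg and Leavitt path algebras over arbitrary rings}, arXiv preprint, March 2021.

\bibitem{ringrose} J. R. Ringrose, \emph{On some algebras of operators}, Proc. London Math. Soc. (3) \textbf{15} (1965), 61--83.

\bibitem{sasiada} E. S\k{a}siada and P. M. Cohn, \emph{An example of a simple radical ring}, J. Algebra \textbf{5} (1967), 373--377.

\bibitem{st} V. S. Shulman and Yu. V. Turovskii, \emph{Topological radicals, I. Basic properties, tensor products and joint quasinilpotence}, Banach Center Publ. \textbf{67} (2005), 293--333.

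\bibitem{smoktunowicz} A. Smoktunowicz, \emph{A simple nil ring exists}, Comm. Algebra \textbf{30} (2002), 27--59.

\bibitem{steinberg} B. Steinberg, \emph{Ideals of \'etale groupoid algebras and Exel's Effros--Hahn conjecture}, arXiv:1810.10580.

\end{thebibliography}

\end{document}
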